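\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\cat}{{}^{\frown}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{openq}[theorem]{Open Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Arbitrarily Large Reflexive Abelian Groups in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
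In \cite{Shelah}, Shelah constructs a reflexive abelian group of cardinality at least the first measurable cardinal, and he obtains arbitrarily large reflexive groups from additional set-theoretic hypotheses. It was left open whether these hypotheses can be removed.

We show that they can. It is a theorem of ZFC that
\begin{enumerate}
\item for every infinite $\lambda$ there is a reflexive group of cardinality $\lambda^{\aleph_0}$;
\item the members of any set of reflexive groups can be jointly embedded, as direct summands, in one reflexive group; and
\item every free abelian group is a pure subgroup of a reflexive group.
\end{enumerate}
Under the Singular Cardinal Hypothesis, it follows that every infinite cardinal is the size of a reflexive group.

One step of the proof resembles a criterion of Boney and Souldatos, under which a set equipped with a Boolean algebra of subsets can be enlarged exactly when the algebra has a suitably complete non-principal ultrafilter.
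\end{abstract}

\maketitle

\section{Background}

All groups in this paper are abelian. The \emph{dual} of $A$ is $A^*=\Hom(A,\Z)$. The group $A$ is \emph{reflexive} if the evaluation map $A\to A^{**}$ is an isomorphism, and \emph{torsionless} if this map is injective. We are concerned with the following question, which is left open in \cite{Shelah}.

\begin{question}\label{q}
Does ZFC prove that there are reflexive groups of arbitrarily large cardinality?
\end{question}

Two classical facts explain why set theory is involved. Both can be found in \cite[Chapter III]{EM}. The first goes back to Specker \cite{Specker}, and the second to \L o\'s and Zeeman. We write $\mu$ for the first measurable cardinal; if there is none, then every cardinal counts as being below $\mu$.

\begin{fact}\label{specker}
For any groups $B_n$ and any homomorphism $\varphi:\prod_{n<\omega}B_n\to\Z$, there is $N<\omega$ such that $\varphi$ vanishes on $\prod_{n\ge N}B_n$. Consequently $(\prod_n B_n)^*=\bigoplus_n B_n^*$, and a direct sum of countably many reflexive groups is reflexive.
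\end{fact}

\begin{fact}\label{los}
The free group $\Z^{(\lambda)}$ of rank $\lambda$ is reflexive if and only if $\lambda<\mu$.
\end{fact}

So free groups answer Question \ref{q} when there are no measurable cardinals. From $\mu$ on they stop working, because the limit along a countably complete non-principal ultrafilter is a new element of the double dual. Eklof and Mekler \cite{EM} record the problem of whether any reflexive group at all has cardinality at least $\mu$.

Shelah \cite{Shelah} solved that problem positively. His construction uses almost disjoint families of countable sets which have a member inside every sufficiently large set. He also obtained arbitrarily large reflexive groups in this way, but under hypotheses that are not known to follow from ZFC. To our knowledge these are the strongest earlier results.

Our main result answers Question \ref{q}.

\begin{theorem}\label{main}
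Let $\lambda$ be an infinite cardinal.
\begin{enumerate}
\item There is a reflexive group of cardinality $\lambda^{\aleph_0}$.
\item Given at most $\lambda$ reflexive groups $A_\alpha$, each of cardinality at most $\lambda$, there is a reflexive group of cardinality at most $\lambda^{\aleph_0}$ which contains $\bigoplus_\alpha A_\alpha$ as a pure subgroup, with each $A_\alpha$ a direct summand.
\end{enumerate}
\end{theorem}

The groups are given by an explicit definition, which is the same for every $\lambda$. We avoid Shelah's almost disjoint families, and we do not decide whether they always exist.

The approach has a parallel in work of Boney and Souldatos \cite{BS} on the Hanf number for joint embedding. Following an example of Baldwin and Shelah, they consider structures $(K,P,Q)$, where $P$ is a Boolean algebra of subsets of $K$ and $Q$ is a collection of sequences from $P$ whose intersections lie in $P$. They show that $K$ can be enlarged exactly when $P$ has a non-principal ultrafilter that is \emph{$Q$-complete}, meaning that it is closed under the intersections listed in $Q$ \cite[Lemma 3.2]{BS}. For countable sequences, this makes the full power set of any infinite $\kappa<\mu$ a maximal structure, while every structure of size at least $\mu$ can be enlarged \cite[Lemmas 3.7 and 3.9]{BS}. This is the same threshold as in Fact \ref{los}.

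We use their notation and terminology. As in their criterion, the obstruction depends on $P$ and $Q$, and we are free to choose these. We choose them so that all the countably complete non-principal ultrafilters on the index set describe a single new point, and we put that point into $K$ from the start. After this, every $Q$-complete ultrafilter is given by a point of $K$. The difficulty is to arrange at the same time that $P$ is determined by its traces on compact sets, and that all compact sets are small.

The passage from such a structure to a reflexive group follows known lines. Mr\'owka \cite{Mrowka} proved a compact support theorem for homomorphisms on groups of continuous integer-valued functions. Eda and Ohta \cite{EdaOhta} computed the double duals of these groups by restricting to compact sets. Section \ref{reflexivity} is their method, adapted to varying coefficient groups and proved in full. Our building block is the countable sequential space of Arhangel'ski\u{\i} and Franklin \cite{AF}. The new ingredient is the way in which copies of this space are tied together, in Definition \ref{tests}(b).

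Theorem \ref{main} does not give every cardinal in every model of ZFC. By Theorem \ref{spectrum}, only the following case remains.

\begin{openq}
Suppose that $\mu\le\nu<\lambda<\nu^{\aleph_0}$. Must there be a reflexive group of cardinality exactly $\lambda$?
\end{openq}

Section \ref{example} defines the structure and the group, and Section \ref{reflexivity} proves that the group is reflexive. Theorem \ref{main} is deduced in Section \ref{jep}. Section \ref{subgroups} shows that, if $\mu$ exists, some torsionless groups lie in no reflexive group.

\section{The main example}\label{example}

Fix a set $\Lambda$, of any cardinality. There are two obvious groups of functions $\Lambda\to\Z$ to try. The functions of finite support fail by Fact \ref{los}. The functions of countable support fail for the opposite reason: their dual is $\Z^{(\Lambda)}$, which is too small to detect that supports are countable, and their double dual is all of $\Z^\Lambda$.

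Our functions will have countable support, but this will be a consequence of their behavior along certain $\omega$-sequences. The dual can detect such behavior, by Fact \ref{specker}. To make room for these sequences, we replace each element of $\Lambda$ by a tree.

Let $T={}^{<\omega}\omega$ be the tree of finite sequences of natural numbers. Set
\[
K=(\Lambda\times T)\cup\{\infty\},\qquad T_\alpha=\{\alpha\}\times T\quad(\alpha\in\Lambda),
\]
where $\infty$ is a new point. ``Almost all'' means all but finitely many.

\begin{definition}\label{tests}
A \emph{test sequence} is a sequence in $K$ of one of the following two kinds. Each has a designated \emph{limit}.
\begin{enumerate}[(a)]
\item For $\alpha\in\Lambda$ and $s\in T$, the \emph{vertical} sequence $\langle(\alpha,s\cat n)\mid n<\omega\rangle$ has limit $(\alpha,s)$.
\item For pairwise distinct $\alpha_n\in\Lambda$ and $t\in{}^\omega\omega$, the \emph{diagonal} sequence $\langle(\alpha_n,t\rest n)\mid n<\omega\rangle$ has limit $\infty$.
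\end{enumerate}
\end{definition}

A diagonal sequence moves to a different tree at each step, but it follows the same branch $t$ in all of them.

\begin{definition}\
\begin{enumerate}
\item $P$ is the set of all $W\subseteq K$ such that, for every test sequence $\langle x_n\rangle$ with limit $x$, the equivalence $x_n\in W\iff x\in W$ holds for almost all $n$.
\item $Q$ is the set of all partitions $\langle W_n\mid n<\omega\rangle$ of $K$ into members of $P$. Empty pieces are allowed.
\item An ultrafilter on $P$ is \emph{$Q$-complete} if it contains a piece of every partition in $Q$.
\item For $x\in K$, let $U_x=\{W\in P\mid x\in W\}$.
\item A set $S\subseteq K$ is \emph{compact} if every cover of $S$ by members of $P$ has a finite subcover.
\end{enumerate}
\end{definition}

The set $P$ is closed under complements and finite unions, so it is a Boolean algebra of subsets of $K$. Clause (3) is the completeness notion of \cite{BS}, for all countable sequences from $P$ whose intersection is in $P$, restated in terms of partitions. Unlike in \cite{BS}, singletons need not belong to $P$, and the ultrafilters $U_x$ take the place of the principal ones.

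For $s\in T$ and $k<\omega$, set
\[
N(s,k)=\{s\}\cup\{u\in T\mid s\cat n\subseteq u\text{ for some }n\ge k\}.
\]
In particular, $N(s,0)$ is the set of all extensions of $s$, and $N(\emptyset,0)=T$.

\begin{proposition}\label{basic}
Let $s\in T$.
\begin{enumerate}
\item For all $\alpha\in\Lambda$ and $k<\omega$, the set $\{\alpha\}\times N(s,k)$ is in $P$.
\item If $\alpha_k\in\Lambda$, $k<\omega$, are pairwise distinct, then $\bigcup_{k<\omega}\{\alpha_k\}\times N(s,k)$ is in $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with vertical sequences. If $u\in N(s,k)$, then $u\cat n\in N(s,k)$ for all $n\geq k$. If $u\notin N(s,k)$, then $u\cat n\in N(s,k)$ only when $u\cat n=s$, which happens for at most one $n$. This handles vertical sequences in both (1) and (2).

Neither set contains $\infty$, so it remains to show that each contains only finitely many terms of a diagonal sequence $\langle(\beta_n,t\rest n)\rangle$. For (1), at most one term lies in $T_\alpha$. For (2), suppose that $n>|s|$ and $(\beta_n,t\rest n)\in\{\alpha_k\}\times N(s,k)$. Then $k\le t(|s|)$. There are finitely many such $k$, and for each of them there is at most one $n$ with $\beta_n=\alpha_k$.
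\end{proof}

So a member of $P$ can meet infinitely many trees and still omit $\infty$. The next lemma says that it cannot meet uncountably many.

\begin{lemma}\label{countable}
If $W\in P$ and $\infty\notin W$, then $W$ is countable.
\end{lemma}

\begin{proof}
For $u\in T$, let $E_u=\{\alpha\in\Lambda\mid(\alpha,u)\in W\}$. Assume that $W$ is uncountable. Since $T$ is countable, $E_s$ is uncountable for some $s$.

The vertical sequences give $E_u\subseteq\bigcup_{n<\omega}E_{u\cat n}$ for every $u$. So if $E_u$ is uncountable, then so is $E_{u\cat n}$ for some $n$. By recursion, we find $t\in{}^\omega\omega$ extending $s$ such that $E_{t\rest n}$ is uncountable for all $n\ge|s|$.

Choose pairwise distinct $\alpha_n\in\Lambda$ with $\alpha_n\in E_{t\rest n}$ for all $n\ge|s|$. Almost all terms of the diagonal sequence $\langle(\alpha_n,t\rest n)\rangle$ lie in $W$, but its limit does not. This contradicts $W\in P$.
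\end{proof}

We can now show that there is no room for a new point.

\begin{lemma}\label{points}
Every $Q$-complete ultrafilter on $P$ equals $U_x$ for some $x\in K$.
\end{lemma}

\begin{proof}
Let $U$ be an ultrafilter on $P$ that differs from every $U_x$. For each $x\in K$, choose $W_x\in P\setminus U$ with $x\in W_x$. By Lemma \ref{countable}, $K\setminus W_\infty$ is countable. So there are $x_n\in K$, $n<\omega$, such that the sets $W_{x_n}$ cover $K$. The sets $W_{x_n}\setminus\bigcup_{m<n}W_{x_m}$ form a partition in $Q$ with no piece in $U$. Hence $U$ is not $Q$-complete.
\end{proof}

For example, let $D$ be a countably complete non-principal ultrafilter on $\Lambda$ and let $s\in T$. Then the sets $W\in P$ with $\{\alpha\mid(\alpha,s)\in W\}\in D$ form a $Q$-complete ultrafilter. By Lemma \ref{countable} it is $U_\infty$, whatever $D$ and $s$ are.

\begin{lemma}\label{compact}
Every compact subset of $K$ is countable.
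\end{lemma}

\begin{proof}
Let $S\subseteq K$ be uncountable. There are $s\in T$ and pairwise distinct $\alpha_k$ such that $(\alpha_k,s)\in S$ for all $k<\omega$. By Proposition \ref{basic}, the sets $\{\alpha_k\}\times N(s,k)$, together with the complement of their union, partition $K$ into members of $P$. Infinitely many pieces meet $S$, so $S$ is not compact.
\end{proof}

We turn to the group. Fix a family of groups $\mathbf A=\langle A_\alpha\mid\alpha\in\Lambda\rangle$. The reader interested only in Question \ref{q} may take every $A_\alpha$ to be $\Z$. We identify the zero elements of all the $A_\alpha$.

\begin{definition}\label{group}
$G=G(\mathbf A)$ is the group, under pointwise addition, of all functions $f$ on $K$ such that
\begin{enumerate}
\item $f(\infty)=0$, and $f(x)\in A_\alpha$ whenever $x\in T_\alpha$; and
\item for every test sequence $\langle x_n\rangle$ with limit $x$, we have $f(x_n)=f(x)$ for almost all $n$.
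\end{enumerate}
For $f\in G$ and $W\in P$, set $\supp f=\{x\in K\mid f(x)\ne0\}$ and $G_W=\{f\in G\mid\supp f\subseteq W\}$.
\end{definition}

\begin{observation}\label{obs}\
\begin{enumerate}
\item\label{o:supp} If $f\in G$, then $\supp f\in P$. By Lemma \ref{countable}, $\supp f$ is countable.
\item\label{o:fibre} If $f\in G$ and $a\in A_\alpha$, then $\{x\in T_\alpha\mid f(x)=a\}\in P$. If $W\in P$ and $W\subseteq T_\alpha$, then the function $a\cdot1_W$, equal to $a$ on $W$ and to $0$ elsewhere, is in $G$. Both statements use that a diagonal sequence meets $T_\alpha$ at most once.
\item\label{o:cut} If $f\in G$ and $W\in P$, then the function equal to $f$ on $W$ and to $0$ elsewhere is in $G$. So $G_{W\cup W'}=G_W+G_{W'}$ for $W,W'\in P$.
\item\label{o:prod} Let $\langle W_n\rangle\in Q$. Almost all terms of a test sequence lie in the piece that contains its limit. So every union of pieces is in $P$, and any choice of functions $f_n\in G_{W_n}$ glues to an element of $G$. Together with (\ref{o:cut}), this identifies $G$ with $\prod_{n<\omega}G_{W_n}$.
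\end{enumerate}
\end{observation}

\section{Reflexivity}\label{reflexivity}

In this section we prove that $G$ is reflexive whenever all the $A_\alpha$ are. In \cite{BS}, a new point of an extension gives rise to a $Q$-complete ultrafilter. Here it is a homomorphism $G\to\Z$ that gives rise to such ultrafilters.

For $\varphi\in G^*$, set
\[
I_\varphi=\{W\in P\mid\varphi\text{ vanishes on }G_W\}.
\]
By Observation \ref{obs}(\ref{o:cut}), this is an ideal of $P$, possibly improper.

\begin{lemma}\label{complete}
Let $\varphi\in G^*$. Every ultrafilter on $P$ that is disjoint from $I_\varphi$ is $Q$-complete.
\end{lemma}

\begin{proof}
Let $U$ be such an ultrafilter and let $\langle W_n\rangle\in Q$. By Observation \ref{obs}(\ref{o:prod}) and Fact \ref{specker}, there is $N$ such that $\bigcup_{n\ge N}W_n\in I_\varphi$. So $U$ contains $\bigcup_{n<N}W_n$, and hence it contains $W_n$ for some $n<N$.
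\end{proof}

\begin{lemma}\label{support}
For every $\varphi\in G^*$ there is a compact $S\subseteq K$ such that $\varphi(f)=0$ whenever $f\in G$ vanishes on $S$.
\end{lemma}

\begin{proof}
Set $S=K\setminus\bigcup I_\varphi$ and $F=\{K\setminus W\mid W\in I_\varphi\}$, so that $S=\bigcap F$. By Lemmas \ref{complete} and \ref{points}, every ultrafilter on $P$ that contains $F$ is of the form $U_x$, and necessarily $x\in S$. This gives the following.
\begin{itemize}
\item[$(*)$] If $\mathcal C\subseteq P$ and $\mathcal C\cup F$ has the finite intersection property, then $S\cap\bigcap\mathcal C\ne\emptyset$.
\end{itemize}

First we show that $S$ is compact. Suppose that no finite subfamily of $\mathcal W\subseteq P$ covers $S$. Then $(*)$ applies to $\mathcal C=\{K\setminus W\mid W\in\mathcal W\}$, so $\mathcal W$ does not cover $S$.

Next suppose that $f\in G$ and $\varphi(f)\ne0$. Then $\supp f\notin I_\varphi$. Since $I_\varphi$ is an ideal, $(*)$ applies to $\mathcal C=\{\supp f\}$. So $f$ does not vanish on $S$.
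\end{proof}

Thus every element of $G^*$ factors through one of the groups
\[
G\rest S=\{f\rest S\mid f\in G\},\qquad S\text{ compact}.
\]
These groups are easy to describe.

\begin{lemma}\label{restriction}
If $S$ is compact, then $G\rest S$ is a direct sum of countably many groups, each isomorphic to some $A_\alpha$.
\end{lemma}

\begin{proof}
Set $S_\alpha=S\cap T_\alpha$ and $P_\alpha=\{W\cap S_\alpha\mid W\in P\}$. Let $H_\alpha$ be the group of functions on $S$ generated by the $a\cdot1_V$, for $a\in A_\alpha$ and $V\in P_\alpha$. By Observation \ref{obs}(\ref{o:fibre}), $H_\alpha\subseteq G\rest S$.

Let $f\in G$. The set $K\setminus\supp f$ and the sets $\{x\in T_\alpha\mid f(x)=a\}$, for $\alpha\in\Lambda$ and $0\ne a\in A_\alpha$, partition $K$ into members of $P$. Finitely many of them cover $S$, so $f\rest S\in\sum_\alpha H_\alpha$. The sets $S_\alpha$ are disjoint, and hence
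\[
G\rest S=\bigoplus_{\alpha\in\Lambda}H_\alpha.
\]
By Lemma \ref{compact}, only countably many $S_\alpha$ are non-empty. It remains to show, for each such $\alpha$, that $H_\alpha$ is a countable direct sum of copies of $A_\alpha$.

We claim that $P_\alpha$ is countable. Let $P'\subseteq P_\alpha$ be the subalgebra generated by the traces on $S_\alpha$ of the sets $\{\alpha\}\times N(s,0)$. It is countable and separates the points of $S_\alpha$. Let $V\in P_\alpha$. Both $V$ and $S_\alpha\setminus V$ are compact, since each is the intersection of $S$ with a member of $P$. Given $x\in V$, cover $S_\alpha\setminus V$ by finitely many members of $P'$ that omit $x$. The complement of their union in $S_\alpha$ is a member of $P'$ that contains $x$ and lies inside $V$. Finitely many of these sets cover $V$, so $V\in P'$. This proves the claim.

By the claim, $P_\alpha$ is the union of a finite or infinite chain of finite subalgebras $F_0\subset F_1\subset\cdots$, where $F_0=\{\emptyset,S_\alpha\}$ and $F_{i+1}$ comes from $F_i$ by splitting one atom in two. Let $V_0=S_\alpha$, and let $V_{i+1}$ be one of the two new atoms of $F_{i+1}$. By induction on $i$, the $A_\alpha$-valued functions on $S_\alpha$ that are constant on the atoms of $F_i$ form the group $\bigoplus_{j\le i}A_\alpha\cdot1_{V_j}$. Therefore $H_\alpha=\bigoplus_jA_\alpha\cdot1_{V_j}$.
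\end{proof}

For $x\in T_\alpha$, let $\delta_x:G\to A_\alpha$ be evaluation at $x$. Set $\delta_\infty=0$. The next lemma is where it matters that $G$ is defined by conditions on $\omega$-sequences alone.

\begin{lemma}\label{candidate}
Suppose that every $A_\alpha$ is reflexive, and let $\Phi\in G^{**}$. There is $f\in G$ such that
\[
\Phi(\xi\circ\delta_x)=\xi(f(x))\qquad\text{for all }\alpha\in\Lambda,\ x\in T_\alpha\text{ and }\xi\in A_\alpha^*.
\]
\end{lemma}

\begin{proof}
For $x\in T_\alpha$, the map $\xi\mapsto\Phi(\xi\circ\delta_x)$ belongs to $A_\alpha^{**}$. So there is a unique $f(x)\in A_\alpha$ satisfying the displayed equation. Set $f(\infty)=0$. We must check Definition \ref{group}(2).

Let $\langle x_n\rangle$ be a test sequence with limit $x$, and say $x_n\in T_{\alpha_n}$. Either $x=\infty$, or all the $x_n$ lie in the same tree as $x$. In both cases $d_n=\delta_{x_n}-\delta_x$ is a homomorphism $G\to A_{\alpha_n}$. For each $g\in G$, we have $d_n(g)=0$ for almost all $n$. So we may define a homomorphism
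\[
\theta:\prod_{n<\omega}A_{\alpha_n}^*\to G^*,\qquad
\theta(\langle\xi_n\rangle)(g)=\sum_{n<\omega}\xi_n(d_n(g)).
\]
By Fact \ref{specker}, there is $N$ such that $\Phi\circ\theta$ vanishes on the $n$th factor for all $n\ge N$. For such $n$ and every $\xi\in A_{\alpha_n}^*$,
\[
\xi(f(x_n)-f(x))=\Phi(\xi\circ d_n)=0.
\]
Since $A_{\alpha_n}$ is torsionless, $f(x_n)=f(x)$.
\end{proof}

\begin{theorem}\label{reflexive}
If every $A_\alpha$ is reflexive, then $G(\mathbf A)$ is reflexive.
\end{theorem}

\begin{proof}
The homomorphisms $\xi\circ\delta_x$ separate the elements of $G$, so $G\to G^{**}$ is injective. For surjectivity, let $\Phi\in G^{**}$ and take $f\in G$ from Lemma \ref{candidate}. We show that $\Phi(\varphi)=\varphi(f)$ for every $\varphi\in G^*$.

Given $\varphi$, take $S$ from Lemma \ref{support}. Let $H=G\rest S$, and let $\rho:G\to H$ be the restriction map. It is onto and $\varphi$ vanishes on its kernel, so $\varphi=\psi\circ\rho$ for some $\psi\in H^*$.

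By Lemma \ref{restriction} and Fact \ref{specker}, $H$ is reflexive. So there is $h\in H$ such that
\[
\Phi(\eta\circ\rho)=\eta(h)\qquad\text{for all }\eta\in H^*.
\]
Let $x\in S\cap T_\alpha$ and $\xi\in A_\alpha^*$. Taking $\eta$ to be the map $h'\mapsto\xi(h'(x))$, we get
\[
\xi(h(x))=\Phi(\xi\circ\delta_x)=\xi(f(x)).
\]
Hence $h(x)=f(x)$. If $\infty\in S$, then both $h$ and $f$ vanish there. So $h=\rho(f)$, and
\[
\Phi(\varphi)=\Phi(\psi\circ\rho)=\psi(h)=\psi(\rho(f))=\varphi(f).\qedhere
\]
\end{proof}

\begin{remark}
The only property of $\Z$ used in this section is Fact \ref{specker}. So the same proof gives Theorem \ref{reflexive} for modules over any commutative ring that satisfies this fact, that is, over any commutative slender ring.
\end{remark}

\section{Joint embedding and the reflexivity spectrum}\label{jep}

We first prove part (2) of Theorem \ref{main}, and then part (1).

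\begin{theorem}\label{joint}
Let $\lambda$ be infinite and let $\mathbf A=\langle A_\alpha\mid\alpha\in\Lambda\rangle$ be a family of reflexive groups, with $|\Lambda|\le\lambda$ and $|A_\alpha|\le\lambda$ for all $\alpha$. Then $G=G(\mathbf A)$ is reflexive and $|G|\le\lambda^{\aleph_0}$. Moreover, $\bigoplus_\alpha A_\alpha$ embeds as a pure subgroup of $G$, and the image of each $A_\alpha$ is a direct summand.
\end{theorem}

\begin{proof}
Reflexivity is Theorem \ref{reflexive}. An element of $G$ is determined by its restriction to its support, which is countable by Observation \ref{obs}(\ref{o:supp}). So $|G|\le\lambda^{\aleph_0}$.

Define $i_\alpha:A_\alpha\to G$ by $i_\alpha(a)=a\cdot1_{T_\alpha}$, and let $p_\alpha=\delta_{(\alpha,\emptyset)}$. Then $p_\alpha i_\alpha$ is the identity, and $p_\alpha i_\beta=0$ for $\beta\ne\alpha$. So the $i_\alpha$ embed $\bigoplus_\alpha A_\alpha$ in $G$, and each $i_\alpha[A_\alpha]$ is a summand.

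For purity, suppose that $ng=\sum_{\alpha\in E}i_\alpha(a_\alpha)$, where $g\in G$ and $E$ is finite. Applying $p_\alpha$ gives $a_\alpha=n\,p_\alpha(g)$ for $\alpha\in E$. So the sum equals $n\sum_{\alpha\in E}i_\alpha p_\alpha(g)$.
\end{proof}

\begin{corollary}\label{universal}
Every free group is a pure subgroup of a reflexive group. For every infinite $\lambda$, there is a reflexive group of cardinality at most $2^\lambda$ that has a copy of every reflexive group of cardinality at most $\lambda$ as a direct summand.
\end{corollary}

\begin{proof}
For the first statement, let every $A_\alpha$ be $\Z$. For the second, let the $A_\alpha$ list the isomorphism types in question. There are at most $2^\lambda$ of them, and $(2^\lambda)^{\aleph_0}=2^\lambda$.
\end{proof}

\begin{theorem}\label{size}
For every infinite $\lambda$ there is a reflexive group of cardinality $\lambda^{\aleph_0}$.
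\end{theorem}

\begin{proof}
Take $\Lambda=\lambda$ and $A_\alpha=\Z$ for all $\alpha$. By Theorem \ref{joint}, $G$ is reflexive and $|G|\le\lambda^{\aleph_0}$. For each injective sequence $\langle\alpha_k\mid k<\omega\rangle$ in $\lambda$, the characteristic function of $\bigcup_k\{\alpha_k\}\times N(\emptyset,k)$ belongs to $G$, by Proposition \ref{basic}(2). The sets $N(\emptyset,k)$ are non-empty and pairwise distinct, so this function determines the sequence. There are $\lambda^{\aleph_0}$ such sequences.
\end{proof}

Call the class of infinite cardinals that are sizes of reflexive groups the \emph{reflexivity spectrum}. The next theorem collects what we know about it.

\begin{theorem}\label{spectrum}
An infinite cardinal $\lambda$ is in the reflexivity spectrum if
\begin{enumerate}
\item $\lambda<\mu$; or
\item $\nu^{\aleph_0}\le\lambda$ for all $\nu<\lambda$.
\end{enumerate}
\end{theorem}

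\begin{proof}
Case (1) is Fact \ref{los}. Assume (2), so that $\lambda$ is uncountable. If $\cf\lambda>\omega$, then every $\omega$-sequence in $\lambda$ is bounded. So $\lambda^{\aleph_0}=\lambda$, and Theorem \ref{size} applies.

If $\cf\lambda=\omega$, choose infinite cardinals $\lambda_n<\lambda$ with supremum $\lambda$. By Theorem \ref{size}, there are reflexive groups $G_n$ of cardinality $\lambda_n^{\aleph_0}\le\lambda$. Then $\bigoplus_nG_n$ has cardinality $\lambda$, and it is reflexive by Fact \ref{specker}.
\end{proof}

\begin{corollary}
If the Singular Cardinal Hypothesis holds, then there is a reflexive group of every infinite cardinality.
\end{corollary}

\begin{proof}
The hypothesis gives $\nu^{\aleph_0}\le\max\{2^{\aleph_0},\nu^+\}$ for all infinite $\nu$ \cite[Theorem 5.22]{Jech}. Since $2^{\aleph_0}<\mu$, every $\lambda\ge\mu$ satisfies (2) of Theorem \ref{spectrum}.
\end{proof}

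\section{Subgroups of reflexive groups}\label{subgroups}

Every subgroup of a reflexive group is torsionless. In view of Corollary \ref{universal}, one might expect the converse to hold. In this section we show that measurable cardinals remain an obstruction to the converse. We use the standard facts that duals and direct summands of reflexive groups are reflexive.

\begin{lemma}\label{obstruction}
Suppose that $\mu$ exists, and let $A\subseteq\Z^\mu$ be the group of functions with countable support. Then $A$ does not embed in any reflexive group.
\end{lemma}

\begin{proof}
Let $e_\alpha$, $\alpha<\mu$, be the unit vectors, and let $\varphi\in A^*$. Apply Fact \ref{specker} to the restriction of $\varphi$ to $\Z^B$, for each countably infinite $B\subseteq\mu$. We find that $\varphi(e_\alpha)\ne0$ for only finitely many $\alpha$, and that $\varphi=0$ if $\varphi(e_\alpha)=0$ for all $\alpha$. So $\varphi\mapsto\langle\varphi(e_\alpha)\mid\alpha<\mu\rangle$ embeds $A^*$ in $\Z^{(\mu)}$.

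Suppose that $A\subseteq R$ with $R$ reflexive, and let $H$ be the image of the restriction map $R^*\to A^*$. Then $H$ is free, being a subgroup of a free group. Since $R$ is torsionless, each $e_\alpha$ has a non-zero value under some member of $H$. Each member of $H$ is non-zero on only finitely many $e_\alpha$, so $H$ has rank $\mu$.

The surjection $R^*\to H$ splits because $H$ is free. So $H$ is isomorphic to a direct summand of the reflexive group $R^*$, and hence is reflexive. This contradicts Fact \ref{los}.
\end{proof}

\begin{theorem}
Every torsionless group embeds in a reflexive group if and only if there is no measurable cardinal.
\end{theorem}

\begin{proof}
The group of Lemma \ref{obstruction} is torsionless, which gives the left-to-right direction. If there is no measurable cardinal, then every $\Z^\lambda=(\Z^{(\lambda)})^*$ is reflexive by Fact \ref{los}, and every torsionless group embeds in some $\Z^\lambda$.
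\end{proof}

\begin{thebibliography}{9}

\bibitem{AF}
A.~V. Arhangel'ski\u{\i} and S.~P. Franklin, \emph{Ordinal invariants for topological spaces}, Michigan Math. J. \textbf{15} (1968), 313--320.

\bibitem{BS}
W.~Boney and I.~Souldatos, \emph{A lower bound for the Hanf number for joint embedding}, arXiv preprint, 2018.

\bibitem{EdaOhta}
K.~Eda and H.~Ohta, \emph{On abelian groups of integer-valued continuous functions, their $\Z$-duals and $\Z$-reflexivity}, in: Abelian Group Theory (Oberwolfach, 1985), Gordon and Breach, 1987, 241--257.

\bibitem{EM}
P.~C. Eklof and A.~H. Mekler, \emph{Almost Free Modules: Set-theoretic Methods}, revised edition, North-Holland Mathematical Library 65, North-Holland, 2002.

\bibitem{Jech}
T.~Jech, \emph{Set Theory}, third millennium edition, Springer, 2003.

\bibitem{Mrowka}
S.~Mr\'owka, \emph{Structures of continuous functions VIII. Homomorphisms of groups of integer-valued continuous functions}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{20} (1972), 563--566.

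\bibitem{Shelah}
S.~Shelah, \emph{Reflexive abelian groups and measurable cardinals and full MAD families}, Algebra Universalis \textbf{63} (2010), 351--366.

\bibitem{Specker}
E.~Specker, \emph{Additive Gruppen von Folgen ganzer Zahlen}, Portugaliae Math. \textbf{9} (1950), 131--140.

\end{thebibliography}

\end{document}
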